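\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\V}{\mathbb V}
\newcommand{\G}{\mathbb G}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{\intercal}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{The critical H\"older exponent for universal connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a metric connection on a real vector bundle over a closed $n$-manifold can be induced by a $C^\alpha$ embedding of codimension $k\leq n$ in a trivial bundle. The critical exponent is $\frac{n}{2n-k}$: below it topology is the only obstruction, while above it there are flat connections on trivial bundles which cannot be induced. In particular the Narasimhan--Ramanan theorem holds in codimension $n$, independently of the rank, for every $\alpha<1$. The same exponent is the threshold in Gromov's H\"older approximation problem for maps into Stiefel manifolds and free Carnot groups of step two, once their rank is at least $n-k+1$.
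\end{abstract}
\maketitle

\section{Introduction}

This paper is about the flexibility and the rigidity of H\"older maps which induce a given connection. Let $M$ be a closed manifold of dimension $n\geq 2$ and $E\to M$ a real Euclidean vector bundle of rank $r$, with a smooth metric connection $\nabla$. An \emph{embedding of codimension $k$} of $E$ is a continuous family of linear isometries $U(x):E_x\to\R^{r+k}$. A smooth embedding induces $\nabla$ if $\nabla s=U^\T d(Us)$ for all sections $s$. In other words, $\nabla$ is the pull-back of the universal connection under the map $x\mapsto U(E_x)$ into the Grassmannian. In a local orthonormal frame, where $\nabla=d+\omega$, the condition becomes
\begin{equation}\label{e:main}
U^\T dU=\omega\,.
\end{equation}
Narasimhan and Ramanan proved in \cite{NR} that every connection is induced in this way if $k$ is large. The size of $k$ has been studied since, see for instance \cite{Schlafly} and \cite[Section 2.2.6]{PDR}. For smooth maps it has to grow at least like $nr$, although topology asks only for $k=n$.

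By a theorem of Young \cite{Young}, the left hand side of \eqref{e:main} can be integrated along curves as soon as $U\in C^\alpha$ with $\alpha>\frac12$. We show that in this range the problem has a sharp threshold, which depends on the dimension and on the codimension:
\[
\alpha_{n,k}:=\frac{n}{2n-\min\{k,n\}}\,.
\]

\begin{definition}\label{d:induce}
For $\frac12<\alpha\leq1$ we let $\mathscr P^\alpha_k(E,\nabla)$ be the set of $C^\alpha$ embeddings $U$ of codimension $k$ such that $\int_\gamma U^\T dU=\int_\gamma\omega$ for every local orthonormal frame and every Lipschitz curve $\gamma$ in its domain.
\end{definition}

\begin{theorem}\label{t:crit}
Let $n\geq2$ and $k\geq1$.
\begin{itemize}
\item[(a)] If $\alpha_{n,k}<\alpha\leq 1$, there is a flat metric connection $\nabla$ on a trivial bundle $E$ over $\RP^n$ such that $\mathscr P^\alpha_k(E,\nabla)$ is empty.
\item[(b)] If $\frac12<\alpha<\alpha_{n,k}$, then for any $(E,\nabla)$ over a closed $n$-manifold every embedding of codimension $k$ is a uniform limit of elements of $\mathscr P^\alpha_k(E,\nabla)$.
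\end{itemize}
\end{theorem}

The manifold of orthonormal $r$-frames in $\R^{r+n}$ is $(n-1)$-connected, so embeddings of codimension $n$ always exist. This gives the following form of the Narasimhan--Ramanan theorem.

\begin{corollary}\label{c:NR}
For every $\frac12<\alpha<1$, every metric connection of rank $r$ over a closed $n$-manifold is induced by a $C^\alpha$ embedding in $\R^{r+n}$.
\end{corollary}

Neither number can be improved. The sum of the tautological line bundle over $\RP^n$ and a trivial bundle has no embedding of codimension $n-1$, since a complement has $w_n\neq0$. Moreover the corollary is false for $\alpha=1$ and large $r$, cf.\ Proposition \ref{p:lip}.

When $\omega=0$, Theorem \ref{t:crit} belongs to a problem of Gromov, who asked in \cite[0.5.C]{GromovCC} for which $\alpha$ the continuous maps into a Carnot--Carath\'eodory space can be uniformly approximated by $\alpha$-H\"older ones. Indeed, for $r\geq 2$ the equation $U^\T dU=0$ defines a distribution of step two on the Stiefel manifold
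\[
\V_{r,k}:=\{U\in\R^{(r+k)\times r}:U^\T U=\Id\}\,.
\]
Its nilpotent model is a Carnot group $\G_{r,k}$ with layers $\R^{k\times r}$ and $\so(r)$, described in Section \ref{s:groups}. The group $\G_{r,1}$ is the free Carnot group of step two on $r$ generators, and $\G_{2,k}$ is the Heisenberg group $\mathbb H^k$.

\begin{theorem}\label{t:carnot}
Let $M$ be a closed $n$-manifold, let $r\geq2$, and let $\mathbb X$ be $\V_{r,k}$ or $\G_{r,k}$ with its Carnot--Carath\'eodory distance.
\begin{itemize}
\item[(a)] If $k<n<r+k$ and $\alpha>\alpha_{n,k}$, the $\alpha$-H\"older maps are not dense in $C^0(M,\mathbb X)$.
\item[(b)] If $\alpha<\alpha_{n,k}$, they are dense.
\end{itemize}
\end{theorem}

For the free group of step two on $r\geq n$ generators the threshold is thus $\frac n{2n-1}$.

The closest earlier results are those of Wenger--Young and Schikorra. In \cite{WY} it is shown that $\alpha$-H\"older maps from planar sets to any Carnot group of step two extend to the plane if $\alpha<\frac23=\alpha_{2,1}$, and that for $\mathbb H^1$ density holds in the same range for every compact domain. The latter is sharp by \cite{GromovCC,Zust}. In \cite{Schikorra} a Nash iteration gives extension and approximation theorems for maps from $n$-dimensional balls to $\mathbb H^k$ when $\alpha<\frac{s+1}{2s+1}$, where $s=\lceil\frac{n+1}k\rceil$. This number is always smaller than $\alpha_{n,k}$. For $n=k+1\geq3$, for instance, it equals $\frac35$, while $\alpha_{k+1,k}=\frac{k+1}{k+2}$ matches Gromov's obstruction for the Heisenberg groups.

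Theorem \ref{t:crit} may also be compared with the threshold problem for the isometric immersions of Nash and Kuiper \cite{Nash,Kuiper}, cf.\ \cite[Section 3.5]{GromovNash}. There the known bounds are far apart: in codimension one, flexibility is known in $C^{1,\alpha}$ for $\alpha<\frac1{2n-1}$ by \cite{Inauen}, and positively curved surfaces are rigid for $\alpha>\frac23$ by Borisov's theorem, see \cite{CDS}. De Lellis and Inauen proved in \cite{DLI} that the differential of a $C^{1,\alpha}$ isometric immersion induces the Levi-Civita connection whenever $\alpha>\frac12$. By part (b), this property alone puts no $C^0$-closed constraint on the tangent planes below $\alpha_{n,k}$. Our embeddings of $TM$ are in general not differentials of maps, so we obtain no new isometric immersions.

Part (a) of both theorems is an elementary covering argument, in the spirit of the dimension estimates of \cite{GromovCC}. Part (b) is a Nash iteration, with mollification as in \cite{CDS}. Three further devices come from the literature on isometric immersions and the Monge--Amp\`ere system: errors along the direction of oscillation are integrated away, as in \cite{CHI}; normal directions are used cyclically, as in \cite{Lewicka}; and data on a closed set are kept by cutting off the perturbations in shrinking layers, as in \cite{HW,DLI,CS}. To reach the exact exponent we correct $k$ coordinate directions at each step, in a window which slides by one place, and we measure all quantities in coordinates which are rescaled anisotropically at each step.

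Two cases are left open.

\begin{question}
For $k<n$, what happens at $\alpha=\alpha_{n,k}$?
\end{question}

\begin{question}
What is the threshold in Theorem \ref{t:carnot} when $n\geq r+k$?
\end{question}

In the second case our arguments place the threshold between $\alpha_{n,k}$ and $\alpha_{r+k-1,k}$. For $\mathbb H^1$ it is the larger value, by \cite{WY}.

\section{Rigidity: Proof of Theorems \ref{t:crit} (a) and \ref{t:carnot} (a)}

\subsection{Preliminaries}
Matrices carry the Euclidean norm. We write $\|f\|_m$ for the sum of the suprema of $|f|,\ldots,|\nabla^mf|$; from now on, when applied to a function, $\nabla$ is the ordinary gradient.

We recall Young's theorem \cite{Young}. If $f,g\in C^\alpha([s,t])$ and $\alpha>\frac12$, the Riemann--Stieltjes integral $\int f\,dg$ exists and
\begin{equation}\label{e:young}
\Big|\int_s^tf\,dg-f(s)\big(g(t)-g(s)\big)\Big|\leq C(\alpha)[f]_\alpha[g]_\alpha|t-s|^{2\alpha}\,,
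\end{equation}
where $[\,\cdot\,]_\alpha$ is the H\"older seminorm. Fix a Riemannian metric on $M$ and, for nearby points, let $P_{xy}:E_y\to E_x$ be the parallel transport along the shortest geodesic.

\begin{lemma}\label{l:pointwise}
Let $\frac12<\alpha\leq1$. A $C^\alpha$ embedding $U$ belongs to $\mathscr P^\alpha_k(E,\nabla)$ if and only if
\begin{equation}\label{e:parallel}
|U(x)^\T U(y)-P_{xy}|\leq C\dist(x,y)^{2\alpha}
\end{equation}
for some constant $C$ and all sufficiently close $x,y$.
\end{lemma}

\begin{proof}
In a chart and a local frame we have $P_{xy}=\Id+\omega_x(y-x)+O(|x-y|^2)$. Hence \eqref{e:parallel} is locally equivalent to
\begin{equation}\label{e:parallel2}
\big|U(x)^\T\big(U(y)-U(x)\big)-\omega_x(y-x)\big|\leq C|x-y|^{2\alpha}\,.
\end{equation}
If $U\in\mathscr P^\alpha_k(E,\nabla)$, this follows from \eqref{e:young} on the segment from $x$ to $y$. Conversely, since $2\alpha>1$, \eqref{e:parallel2} implies that the Riemann sums of the two integrals in Definition \ref{d:induce} have the same limit.
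\end{proof}

The symmetric part of $U(x)^\T(U(y)-U(x))$ is $-\frac12(U(y)-U(x))^\T(U(y)-U(x))$. For $U\in C^\alpha$, therefore, only the skew part of \eqref{e:parallel2} is a restriction.

\subsection{Two matrix groups}\label{s:groups}
Throughout the paper $G$ is one of the closed matrix groups $O(r+k)$ and $\G_{r,k}$. Their Lie algebras $\mathfrak g$ consist, respectively, of the block matrices
\[
Y=\begin{pmatrix}W&-Z^\T\\ Z&N\end{pmatrix}\qquad\text{and}\qquad
Y=\begin{pmatrix}0&-Z^\T&W\\0&0&Z\\0&0&0\end{pmatrix},
\]
with $Z\in\R^{k\times r}$, $W\in\so(r)$ and $N\in\so(k)$. In the second case $\G_{r,k}:=\exp\mathfrak g$. We regard $\R^{k\times r}$ and $\so(r)$ as subspaces of $\mathfrak g$, and we denote by $Y^m$ the $m$-th row of the block $Z$ of $Y$. For any matrix of the size of $Y$, we let $\pi$ be the skew part of the block in the position of $W$. Thus $\pi$ is linear, $\pi(Y)=W$ and $\pi(\Id)=0$. For row vectors $z,z'\in\R^r$ set $z\wedge z':=z^\T z'-z'^\T z\in\so(r)$. Multiplying the blocks, we find in both cases
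\begin{equation}\label{e:bracket}
\pi\big([Z,Y]\big)=-\sum_{m=1}^kZ^m\wedge Y^m\qquad\text{for all }Z\in\R^{k\times r},\ Y\in\mathfrak g\,.
\end{equation}

By the ball-box theorem, cf.\ \cite[0.5.A]{GromovCC}, the Carnot--Carath\'eodory distances are comparable, on compact sets, to
\begin{equation}\label{e:ballbox}
|U-U'|+|U^\T U'-\Id|^{1/2}\ \text{ on }\V_{r,k}\,,\qquad
|g-g'|+|\pi(g^{-1}g')|^{1/2}\ \text{ on }\G_{r,k}\,.
\end{equation}
So, by Lemma \ref{l:pointwise}, for $\frac12<\alpha\leq 1$ the $\alpha$-H\"older maps from $M$ to $\V_{r,k}$ are precisely the elements of $\mathscr P^\alpha_k(M\times\R^r,d)$.

\subsection{A covering estimate}

\begin{lemma}\label{l:null}
Let $k<n$ and $\alpha_{n,k}<\alpha\leq 1$. Let $f$ be a $C^\alpha$ map from $\bar B_1\subset\R^n$ to a Euclidean space. Assume that there are $k$-dimensional linear subspaces $L_x$ with
\[
\dist\big(f(y)-f(x),L_x\big)\leq C|x-y|^{2\alpha}\qquad\text{for all }x,y\in\bar B_1\,.
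\]
Then $\mathcal H^n(f(\bar B_1))=0$.
\end{lemma}

\begin{proof}
Cover $\bar B_1$ by $Cs^{-n}$ balls of radius $s<1$ with centers in $\bar B_1$. The image of each lies within $Cs^{2\alpha}$ of a $k$-dimensional disk of radius $Cs^\alpha$, and is thus covered by $Cs^{-k\alpha}$ balls of radius $s^{2\alpha}$. The $n$-th powers of all these radii add up to at most $Cs^{(2n-k)\alpha-n}$, which tends to $0$ with $s$.
\end{proof}

If $U\in C^\alpha(\bar B_1,\V_{r,k})$ satisfies \eqref{e:parallel2} with $\omega=0$, the lemma applies to the first column of $U$. The space $L_x$ is then the kernel of $U(x)^\T$.

\begin{proof}[Proof of Theorem \ref{t:crit} (a)]
The assumption forces $k<n$. Let $\R^r$ be the exterior algebra of $\R^{n+1}$ and let $E$ be the quotient of $\Sph^n\times\R^r$ by $(x,\xi)\sim(-x,-\xi)$. The trivial connection descends to a flat metric connection $\nabla$ on $E$. For $x\in\Sph^n$, the sum of the exterior and the interior product by $x$ is an orthogonal map of $\R^r$, and it is odd in $x$. Hence $E$ is trivial as a Euclidean bundle.

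An element of $\mathscr P^\alpha_k(E,\nabla)$ would lift to an odd map $U:\Sph^n\to\V_{r,k}$ satisfying \eqref{e:parallel2} with $\omega=0$ in charts. Its first column $f:\Sph^n\to\Sph^{r+k-1}$ is odd, and $\mathcal H^n(f(\Sph^n))=0$ by Lemma \ref{l:null}.

Consider the matrices $A\in\R^{n\times(r+k)}$ with $|A|\leq1$. If $A$ vanishes at a point of $B_\rho(p)$, where $|p|=1$, then $|Ap|\leq\rho$. Such matrices form a set of measure at most $C\rho^n$. Summing over coverings of $f(\Sph^n)$, we see that for almost every $A$ the odd map $Af:\Sph^n\to\R^n$ has no zero. This contradicts the Borsuk--Ulam theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:carnot} (a)]
We can assume $\alpha\leq1$. Identify a closed coordinate ball of $M$ with $\bar B_1$. It is a retract of $M$, so it is enough to find a continuous map $\bar B_1\to\mathbb X$ which cannot be approximated.

We associate a vector valued map $f$ with every map into $\mathbb X$. For $U:\bar B_1\to\V_{r,k}$ it is the first column. For $F:\bar B_1\to\G_{r,k}$ it is $f=F\,(0,0,e_1)$, where $(0,0,e_1)\in\R^r\times\R^k\times\R^r$. In the latter case, if $F(x)^{-1}F(y)=\exp(Z+W)$, then
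\[
f(y)-f(x)=F(x)\big((W-\tfrac12Z^\T Z)e_1,\ Ze_1,\ 0\big)\,.
\]
When $F$ is $\alpha$-H\"older we have $|Z|^2+|W|\leq C|x-y|^{2\alpha}$, and Lemma \ref{l:null} applies with $L_x=F(x)(0\times\R^k\times0)$. In both cases, then, $\mathcal H^n(f(\bar B_1))=0$ for every $\alpha$-H\"older map.

On the other hand, there is a continuous map for which $n$ of the components of $f(x)$ form the vector $\frac x2$. For $\V_{r,k}$ we use $n<r+k$ to choose a unit vector field with this property, and complete it to a frame over the contractible set $\bar B_1$. For $\G_{r,k}$ we take $\exp(Z+W)$, where $Z_{m1}=\frac12x_m$ for $m\leq k$, $W_{j1}=-W_{1j}=\frac12x_{k+j-1}$ for $2\leq j\leq n-k+1$, and all other entries vanish. For any continuous map sufficiently close to this one, the same $n$ components of $f$ cover a ball, by degree theory. Such a map is not $\alpha$-H\"older.
\end{proof}

\section{Flexibility: Proof of Theorems \ref{t:crit} (b) and \ref{t:carnot} (b)}

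Both statements follow from a relative approximation theorem on $\R^n$, whose proof takes up the rest of the paper. Let $\omega$ be an $\so(r)$-valued $1$-form on $\R^n$. We say that a bounded map $F\in C^\alpha(\R^n,G)$ is \emph{$\omega$-horizontal on $S\subset\R^n$} if, for some constant $C$,
\begin{equation}\label{e:hor}
\big|\pi\big(F(x)^{-1}F(y)\big)-\omega_x(y-x)\big|\leq C|x-y|^{2\alpha}\qquad\text{for all }x,y\in S\,.
\end{equation}
Here $C^\alpha$ refers to the Euclidean norm of matrices. If $\omega$ is bounded, it suffices to check \eqref{e:hor} for nearby points.

\begin{theorem}\label{t:main}
Let $\frac12<\alpha<\alpha_{n,k}$, let $\omega$ be smooth with compact support and let $S\subset\R^n$ be closed, possibly empty. Assume that $H\in C^\alpha(\R^n,G)$ is bounded and $\omega$-horizontal on $S$. Then for every $\varepsilon>0$ there is $F\in C^\alpha(\R^n,G)$ such that
\[
\|F-H\|_0<\varepsilon\,,\qquad F=H\text{ on }S\,,\qquad F\text{ is $\omega$-horizontal on }\R^n\,.
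\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:crit} (b)]
Take finitely many charts of $M$, each with image $\R^n$, whose unit balls cover $M$. Fix an orthonormal frame of $E$ in each of them, and let $S_j$ be the union of the first $j$ closed unit balls. We construct $C^\alpha$ embeddings $U_j$ which satisfy \eqref{e:parallel} for nearby points of $S_j$, each as close as we like to the previous one. By Lemma \ref{l:pointwise}, the last of them proves the theorem. Let $U_0$ be a smooth approximation of the given embedding.

Suppose we have $U_{j-1}$, and work in the $j$-th chart. Over $\bar B_3$ the orthogonal complement of the range of $U_{j-1}$ has a continuous orthonormal frame. Smoothing it, applying $\Id-U_{j-1}U_{j-1}^\T$ and orthonormalizing, we get one of class $C^\alpha$. Thus $U_{j-1}$ consists of the first $r$ columns of a map $H\in C^\alpha(\bar B_3,O(r+k))$. Extend $H$ to $\R^n$ by radial retraction, and cut $\omega$ off outside $\bar B_3$. By \eqref{e:parallel2}, $H$ is $\omega$-horizontal on $S:=S_{j-1}\cap\bar B_3$.

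Let $F$ be given by Theorem \ref{t:main} and let $U'$ consist of its first $r$ columns. By the remark after Lemma \ref{l:pointwise}, $U'$ satisfies \eqref{e:parallel2}. Choose $\zeta\in C_c^\infty(B_3,[0,1])$ equal to $1$ on $B_2$ and set
\[
U_j:=A(A^\T A)^{-1/2}\,,\qquad A:=\zeta U'+(1-\zeta)U_{j-1}\,.
\]
For small $\varepsilon$ this is a $C^\alpha$ embedding of $E$ close to $U_{j-1}$. It equals $U_{j-1}$ on $S_{j-1}$ and $U'$ on $B_2$. Two sufficiently close points of $S_j$ lie both in $S_{j-1}$ or both in $B_2$, so $U_j$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:carnot} (b)]
We can assume $\alpha>\frac12$. For $\V_{r,k}$ the claim is Theorem \ref{t:crit} (b) for the trivial connection. For $\G_{r,k}$ we run the induction above with $\omega=0$. The map $H$ is now the previous approximation itself, and the interpolation with $\zeta$ is done linearly in exponential coordinates. The final map is $\alpha$-H\"older by \eqref{e:ballbox}.
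\end{proof}

\section{Towards a Proof of Theorem \ref{t:main}: Main Iteration}

For a smooth map $F$ with values in $G$ and a smooth form $\omega=\sum_i\omega_i\,dx_i$ we set
\[
\Theta_i:=F^{-1}\partial_iF\in\mathfrak g\,,\qquad D_i:=\pi(\Theta_i)-\omega_i\in\so(r)\,.
\]
The $D_i$ are the components of the defect which we have to remove. A step of the iteration acts on a set $J$ of coordinate directions. Each $i\in J$ receives its own row $c(i)$ of $\R^{k\times r}$, in which we put an oscillation along $x_i$. We state the step in coordinates where these oscillations have frequency $1$ and the data vary at the lower frequency $\tau$.

\begin{proposition}\label{p:stage}
There is a constant $C_0=C_0(n,r,k)\geq2$ with the following property. Let $0<a\leq\tau\leq1$, let $J\subset\{1,\ldots,n\}$ and let $c:J\to\{1,\ldots,k\}$ be injective. Let $F$ and $\omega$ be smooth on an open set $\Omega\subset\R^n$. Let $\chi\in C^\infty(\R^n,[0,1])$ satisfy $\|\nabla\chi\|_1\leq\tau$ and $B_1(x)\subset\Omega$ for all $x\in\spt\chi$. Assume that on $\Omega$
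\begin{align}
&|\Theta_i|\leq a\,,\quad|\nabla\Theta_i|\leq\tau a\,,\quad|D_i|\leq a^2\,,\quad|\nabla D_i|\leq\tau a^2&&\text{for all }i\,,\label{e:A}\\
&|\Theta_i^m|\leq\tau a&&\text{for }i\in J,\ m\neq c(i)\,,\label{e:B}\\
&|D_i|\leq\tau a^2\quad\text{where }\chi<1&&\text{for all }i\,.\label{e:C}
\end{align}
Then there is $X\in C^\infty(\R^n,\mathfrak g)$, supported in $\spt\chi$, with
\begin{equation}\label{e:X}
|X|\leq C_0a\,,\qquad|\pi(X)|\leq C_0a^2\,,
\end{equation}
such that the quantities $\tilde\Theta_i$, $\tilde D_i$ of the map $\tilde F:=Fe^X$ satisfy on $\Omega$
\begin{align}
&\|\tilde\Theta_i\|_1\leq C_0a\,,&&\|\tilde D_i\|_1\leq C_0a^2&&\text{for all }i\,,\label{e:outA}\\
&\|\tilde\Theta_i^m\|_0\leq C_0\tau a\,,&&\|\tilde D_i\|_1\leq C_0\tau a^2&&\text{for }i\in J,\ m\neq c(i)\,.\label{e:outB}
\end{align}
\end{proposition}

\section{Proof of Proposition \ref{p:stage}}

In this section $C$ depends only on $n$, $r$ and $k$, and $O(b)$ stands for a function with $C^1$ norm at most $Cb$. Outside $\spt\chi$ we will have $\tilde F=F$, and there the conclusions follow from \eqref{e:A}--\eqref{e:C}. We can therefore work on the open $\frac12$-neighborhood of $\spt\chi$.

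\subsection{Mollification}
Fix a standard mollifier $\varphi\in C^\infty_c(B_{1/2})$. For $i\in J$ define
\[
A_i:=a^{-2}D_i*\varphi\,,\qquad b_i:=a^{-1}\Theta_i^{c(i)}*\varphi\,.
\]
From \eqref{e:A} we get
\begin{equation}\label{e:slow}
|A_i|+|b_i|\leq2\,,\qquad\nabla A_i=O(\tau)\,,\qquad\nabla b_i=O(\tau)\,.
\end{equation}
Any function $f$ satisfies $\|f-f*\varphi\|_1\leq C\|\nabla f\|_0$. Together with \eqref{e:A} and \eqref{e:B} this gives, for $i\in J$,
\begin{equation}\label{e:moll}
D_i=a^2A_i+O(\tau a^2)\,,\qquad
\Theta_i^m=\begin{cases}ab_i+O(\tau a)&\text{if }m=c(i)\,,\\ O(\tau a)&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Perturbation}
For $A\in\so(r)$ consider the closed curve of row vectors
\[
z(t,A):=\sum_{p=1}^r\Big(\cos(pt)\,e_p^\T-\frac{\sin(pt)}p\,e_p^\T A\Big)\,,
\]
and denote its $t$-derivative by $\dot z$. The curve has mean zero, and the orthogonality of the trigonometric system yields
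\[
\frac1{2\pi}\int_0^{2\pi}z\wedge\dot z\,dt=-\sum_{p=1}^re_p^\T\wedge(e_p^\T A)=-(A-A^\T)=-2A\,.
\]
Consequently, for $s\in\R$ and any row vector $b$, the function
\begin{equation}\label{e:w}
w(t,s,A,b):=-\int_0^t\Big(s^2A+s\,z(t',A)\wedge\big(b+\tfrac s2\dot z(t',A)\big)\Big)\,dt'
\end{equation}
is $2\pi$-periodic in $t$. It is a polynomial in the other variables. We set $X:=Z+W$, where $Z\in\R^{k\times r}$ and $W\in\so(r)$ are given by
\[
Z^{c(i)}:=a\chi\,z(x_i,A_i)\quad\text{for }i\in J\,,\qquad
W:=a^2\sum_{i\in J}w(x_i,\chi,A_i,b_i)\,,
\]
and the remaining rows of $Z$ are zero. Both maps vanish where $\chi=0$, so they extend smoothly by zero to $\R^n$. By \eqref{e:slow},
\begin{equation}\label{e:ZW}
\|Z\|_2\leq Ca\,,\qquad\|W\|_2\leq Ca^2\,.
\end{equation}
This proves \eqref{e:X}.

\subsection{Error estimation}
The formula for the derivative of the exponential map gives
\[
\tilde\Theta_j=e^{-X}\Theta_je^X+e^{-X}\partial_je^X=\sum_{l\geq0}\frac{(-\ad X)^l}{l!}\Big(\Theta_j+\frac{\partial_jX}{l+1}\Big)\,.
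\]
The functions $X$, $\partial_jX$ and $\Theta_j$ are $O(a)$, so the terms with $l\geq2$ add up to $O(a^3)$. In the term $l=1$, whatever involves $W$ is also $O(a^3)$. Therefore
\begin{equation}\label{e:theta}
\tilde\Theta_j=\Theta_j+\partial_jZ+\partial_jW-\big[Z,\Theta_j+\tfrac12\partial_jZ\big]+O(a^3)\,.
\end{equation}
Applying $\pi$ and using \eqref{e:bracket},
\begin{equation}\label{e:defect}
\tilde D_j=D_j+\partial_jW+\sum_{m=1}^kZ^m\wedge\big(\Theta_j^m+\tfrac12\partial_jZ^m\big)+O(a^3)\,.
\end{equation}
In view of \eqref{e:A} and \eqref{e:ZW}, these two identities prove \eqref{e:outA}.

Now let $j\in J$. A derivative which falls on $\chi$, $A_i$ or $b_i$ produces a factor $O(\tau)$. Writing $z_j$ and $\dot z_j$ for $z$ and $\dot z$ evaluated at $(x_j,A_j)$, we thus have
\[
\partial_jZ^m=\begin{cases}a\chi\dot z_j+O(\tau a)&\text{if }m=c(j)\,,\\O(\tau a)&\text{otherwise,}\end{cases}
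\]
and, by \eqref{e:w},
\begin{equation}\label{e:dW}
\partial_jW=-a^2\chi^2A_j-a^2\chi\,z_j\wedge\big(b_j+\tfrac\chi2\dot z_j\big)+O(\tau a^2)\,.
\end{equation}
Recall that $a\leq\tau$. For $m\neq c(j)$, \eqref{e:theta} and \eqref{e:moll} give
\[
\tilde\Theta_j^m=\Theta_j^m+\partial_jZ^m+O(a^2)=O(\tau a)\,.
\]
For the same reason the terms with $m\neq c(j)$ in \eqref{e:defect} are $O(\tau a^2)$. The term with $m=c(j)$ equals $a^2\chi z_j\wedge(b_j+\frac\chi2\dot z_j)+O(\tau a^2)$, and its main part cancels against \eqref{e:dW}. What remains is
\[
\tilde D_j=D_j-a^2\chi^2A_j+O(\tau a^2)=(1-\chi^2)D_j+O(\tau a^2)\,.
\]
Finally $(1-\chi^2)D_j=O(\tau a^2)$: its size is controlled by \eqref{e:C}, and its gradient by \eqref{e:A} and the bound on $\nabla\chi$. This proves \eqref{e:outB} and the proposition.\qed

\section{Proof of Theorem \ref{t:main}}

\subsection{First approximation}
Set $\delta(x):=\min\{\dist(x,S),1\}$, with $\delta\equiv1$ if $S$ is empty. We first replace $H$ by a map which is smooth outside $S$ and whose defect vanishes at $S$ at the natural rate.

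\begin{lemma}\label{l:first}
There are a constant $L\geq1$ and a map $F_0:\R^n\to G$, smooth outside $S$ and equal to $H$ on $S$, such that $\|F_0-H\|_0<\frac\varepsilon2$ and
\begin{equation}\label{e:first1}
|\Theta_i|+\delta|\nabla\Theta_i|\leq L\delta^{\alpha-1}\,,\qquad|D_i|+\delta|\nabla D_i|\leq L\delta^{2\alpha-1}\qquad\text{on }\R^n\setminus S\,.
\end{equation}
Moreover, if $\delta(x)<1$ and $\bar x$ is a point of $S$ nearest to $x$, then $g:=H(\bar x)^{-1}F_0(x)$ satisfies
\begin{equation}\label{e:first2}
|g-\Id|\leq L\delta(x)^\alpha\,,\qquad|\pi(g)-\omega_{\bar x}(x-\bar x)|\leq L\delta(x)^{2\alpha}\,.
\end{equation}
\end{lemma}

The lemma is proved in Section \ref{s:first}.

\subsection{Parameters}
We begin with the directions $J_q$ and the rows $c_q$ used at step $q\geq0$. If $k\geq n$, we let $J_q=\{1,\ldots,n\}$ and $c_q(i)=i$. If $k<n$, we let $J_q$ consist of the residues modulo $n$ of the integers $j=q+1,\ldots,q+k$, and $c_q$ sends the residue of such a $j$ to its residue modulo $k$. In both cases:
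\begin{itemize}
\item[(i)] each direction belongs to $J_q$ for exactly $\min\{k,n\}$ out of any $n$ consecutive values of $q$;
\item[(ii)] $c_q=c_{q+1}$ on $J_q\cap J_{q+1}$.
\end{itemize}
For (ii), note that when $k<n$ the integers $q+1,\ldots,q+k+1$ are distinct modulo $n$.

Put $\beta:=1/\alpha_{n,k}\in[1,2)$, so that $\alpha\beta<1$. Define $\tau\leq\frac12$ by
\[
C_0\tau=\tau^{\alpha\beta}\,.
\]
With $K:=5L\tau^{-3}$ and a small number $0<\ell_0<\frac16$, we set
\[
\ell_q:=\ell_0\tau^{\beta q}\,,\qquad a_q:=K\ell_0^{1/2}\tau^{\alpha\beta q}\,.
\]
Then
\begin{equation}\label{e:param}
a_{q+1}=C_0\tau a_q\,,\qquad a_q\geq K\ell_q^\alpha\,,\qquad\tau^2\ell_q\leq\ell_{q+1}\leq\tfrac12\ell_q\,.
\end{equation}
We take $\ell_0$ so small that $a_0\leq\tau$, hence $a_q\leq\tau$ for all $q$. One more smallness condition will appear below.

The \emph{coordinates of step $q$} are $y_i=\mu_{q,i}x_i$, where $\mu_{0,i}:=K'/\ell_0$ and
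\begin{equation}\label{e:mu}
\mu_{q+1,i}:=\begin{cases}\tau^{-1}\mu_{q,i}&\text{if }i\in J_q\,,\\\tau^{-2}\mu_{q,i}&\text{if }i\notin J_q\,.\end{cases}
\end{equation}
In these coordinates the $i$-th components of the $1$-forms $\Theta$, $D$ and $\omega$ are the original ones divided by $\mu_{q,i}$. By (i) we have $\mu_{q+n,i}=\tau^{-n\beta}\mu_{q,i}$; this is where the value of $\alpha_{n,k}$ comes from. Hence $\mu_{q,i}\ell_q/K'$ is periodic in $q$, and it lies between two positive constants which depend only on $\tau$ and $n$.

Let $\Omega_q:=\{\delta>\ell_q\}$ and let $\chi_q$ be the mollification at scale $\ell_q$ of the indicator function of $\{\delta\geq4\ell_q\}$. Then $\chi_q=1$ on $\{\delta\geq5\ell_q\}$, $\spt\chi_q\subset\{\delta\geq3\ell_q\}$ and $|\nabla^m\chi_q|\leq C(n)\ell_q^{-m}$ for $m=1,2$. We fix $K'=K'(\tau,n)$ so large that $\mu_{q,i}\ell_q\geq1$ and that $\|\nabla\chi_q\|_1\leq\tau$ in the coordinates of step $q$. In these coordinates, the unit balls centered in $\spt\chi_q$ are contained in $\Omega_q$.

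\subsection{Starting the process}
Since $\mu_{q,i}^{-1}\leq\ell_q<\delta$ on $\Omega_q$, \eqref{e:first1} shows that, in the coordinates of step $q$, the map $F_0$ satisfies
\[
|\Theta_i|+|\nabla\Theta_i|\leq L\ell_q^\alpha\,,\qquad|D_i|+|\nabla D_i|\leq L\ell_q\delta^{2\alpha-1}\qquad\text{on }\Omega_q\,.
\]
By \eqref{e:param} and the choice of $K$, it follows that
\begin{equation}\label{e:layer}
|\Theta_i|+|\nabla\Theta_i|\leq\tau a_q\,,\qquad|D_i|+|\nabla D_i|\leq\tau a_q^2\qquad\text{on }\{\ell_q<\delta\leq5\tau^{-2}\ell_q\}\,.
\end{equation}
For $q=0$ these bounds hold on all of $\Omega_0$, because $\delta\leq1$ and $a_0^2=K^2\ell_0$.

\subsection{Induction}
We construct maps $F_q:\R^n\to G$, smooth outside $S$, such that
\begin{itemize}
\item[$(1_q)$] $F_q=F_0$ on $\{\delta<6\ell_q\}$;
\item[$(2_q)$] in the coordinates of step $q$, the map $F_q$ satisfies \eqref{e:A} and \eqref{e:B} on $\Omega_q$, with $a=a_q$, $J=J_q$ and $c=c_q$.
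\end{itemize}
We have just checked this for $q=0$. Given $F_q$, we apply Proposition \ref{p:stage} on $\Omega_q$ with the cutoff $\chi_q$, in the coordinates of step $q$. Assumption \eqref{e:C} holds by $(1_q)$ and \eqref{e:layer}, since $\delta<5\ell_q$ wherever $\chi_q<1$. We obtain a map $X_q$ and set
\[
F_{q+1}:=F_qe^{X_q}\,.
\]
As $X_q=0$ on $\{\delta<3\ell_q\}$, we have $F_{q+1}=F_0$ on this set. This gives $(1_{q+1})$. By \eqref{e:layer} at step $q+1$, it also gives $(2_{q+1})$ on $\Omega_{q+1}\setminus\Omega_q$.

On $\Omega_q$ we transfer \eqref{e:outA} and \eqref{e:outB} to the coordinates of step $q+1$. By \eqref{e:mu}, the $i$-th component of a form is multiplied by $\tau$ if $i\in J_q$ and by $\tau^2$ otherwise, while a gradient gains a further factor of at most $\tau$. For $F_{q+1}$ we find, whether or not $i\in J_q$,
\begin{align*}
|\Theta_i|+\tau^{-1}|\nabla\Theta_i|&\leq C_0\tau a_q=a_{q+1}\,,\\
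|D_i|+\tau^{-1}|\nabla D_i|&\leq C_0\tau^2a_q^2\leq a_{q+1}^2\,.
\end{align*}
This is \eqref{e:A}. To verify \eqref{e:B}, let $i\in J_{q+1}$ and $m\neq c_{q+1}(i)$. If $i\notin J_q$ we use \eqref{e:outA}. If $i\in J_q$, then $m\neq c_q(i)$ by (ii) and we use \eqref{e:outB}. Either way
\[
|\Theta_i^m|\leq C_0\tau^2a_q=\tau a_{q+1}\,,
\]
which completes the induction.

\subsection{Conclusion}
By \eqref{e:X} the maps $F_q$ converge uniformly to a bounded map $F:\R^n\to G$, which equals $H$ on $S$. We have $\|F-F_0\|_0\leq Ca_0$ with $C$ independent of $\ell_0$. We fix $\ell_0$ so small that this is less than $\frac\varepsilon2$. From now on constants may depend on $\ell_0$ too.

Let $0<s:=|x-y|\leq\ell_0$ and choose $q$ with $\ell_{q+1}<s\leq\ell_q$. Then $a_q\leq Cs^\alpha$ and $\mu_{q,i}s\leq C$. For $g\in G$ and $v\in\so(r)$ write $g\approx v$ if
\[
|g-\Id|\leq Cs^\alpha\qquad\text{and}\qquad|\pi(g)-v|\leq Cs^{2\alpha}\,.
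\]
Since $gg'-\Id=(g-\Id)+(g'-\Id)+(g-\Id)(g'-\Id)$, the relations $g\approx v$ and $g'\approx v'$ imply $gg'\approx v+v'$ and $g^{-1}\approx-v$, with a larger constant. The theorem will follow once we show that
\begin{equation}\label{e:goal}
F(x)^{-1}F(y)\approx\omega_x(y-x)\,.
\end{equation}
By \eqref{e:X}, the product $F_q^{-1}F=e^{X_q}e^{X_{q+1}}\cdots$ differs from $\Id+\sum_{p\geq q}X_p$ by at most $Ca_q^2$. Hence $F_q^{-1}F\approx0$ at every point, and it is enough to prove \eqref{e:goal} with $F_q$ in place of $F$.

Assume first that $\delta(x)>3\ell_q$. The segment $\gamma(t)=x+t(y-x)$, $0\leq t\leq1$, then lies in $\Omega_q$. By $(2_q)$, the forms of $F_q$ satisfy $|\Theta(\dot\gamma)|\leq Cs^\alpha$ and $|D(\dot\gamma)|\leq Cs^{2\alpha}$. The curve $g(t):=F_q(x)^{-1}F_q(\gamma(t))$ solves $\dot g=g\,\Theta(\dot\gamma)$, so
\[
\Big|g(1)-\Id-\int_\gamma\Theta\Big|\leq Cs^{2\alpha}\,.
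\]
Applying $\pi$ we get $g(1)\approx\int_\gamma\omega$, and this integral differs from $\omega_x(y-x)$ by at most $Cs^2$.

Assume now that $\delta(x)\leq3\ell_q$. Then $\delta(y)\leq4\ell_q$, and $F_q=F_0$ at both points. Let $\bar x$ and $\bar y$ be nearest points in $S$. All four points are within $Cs$ of each other. From \eqref{e:first2} and the hypothesis on $H$ we obtain
\begin{gather*}
F_0(x)^{-1}H(\bar x)\approx\omega_x(\bar x-x)\,,\qquad H(\bar x)^{-1}H(\bar y)\approx\omega_x(\bar y-\bar x)\,,\\
H(\bar y)^{-1}F_0(y)\approx\omega_x(y-\bar y)\,.
\end{gather*}
Multiplying the three relations gives the claim. This proves Theorem \ref{t:main}, up to Lemma \ref{l:first}.

\subsection{Proof of Lemma \ref{l:first}}\label{s:first}
Let $0<\eta<1$ be small and set $\rho:=\min\{\delta,\eta\}$. Take a smooth Whitney partition of unity $\{\psi_j\}$ on $\R^n\setminus S$ for the $1$-Lipschitz function $\rho$, cf.\ \cite[3.1.13]{Federer}. Thus $\psi_j$ is supported in a ball with center $p_j$ and radius $\frac14\rho(p_j)$, the supports have bounded overlap, and $|\nabla^m\psi_j|\leq C(n)\rho(p_j)^{-m}$ for $m\leq2$. Let $x_j$ be a point of $S$ nearest to $p_j$ if $\rho(p_j)<\eta$, and let $x_j=p_j$ otherwise. For $x\in\spt\psi_j$ we have $|x-x_j|\leq2\rho(x)$, and $x_j\in S$ if $\rho(x)<\frac\eta2$. Define
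\[
T_j(y):=H(x_j)\exp\big(\omega_{x_j}(y-x_j)\big)\in G\,,\qquad\bar H:=\sum_j\psi_jT_j\,.
\]

Fix $x\notin S$ and consider only the indices with $x\in\spt\psi_j$. In this proof $f=O(\rho^\sigma)$ means that $|\nabla^mf(x)|\leq C\rho(x)^{\sigma-m}$ for $m=0,1,2$, with $C$ independent of $x$ and $\eta$. Exponents add under products, and $\psi_j=O(1)$. Let $\bar x$ be any point with $|x-\bar x|\leq\rho(x)$ and put $h:=H(\bar x)$. As $H\in C^\alpha$,
\[
T_j-h=O(\rho^\alpha)\qquad\text{and hence}\qquad\bar H-h=O(\rho^\alpha)\,.
\]
In particular $|\bar H-H|\leq C\eta^\alpha$. The nearest point projection $\mathcal R$ onto $G$ is smooth near the compact closure of $H(\R^n)$. For small $\eta$ we can thus set $F_0:=\mathcal R(\bar H)$ outside $S$ and $F_0:=H$ on $S$, and we have $\|F_0-H\|_0<\frac\varepsilon2$. On $\{\rho\geq\frac\eta2\}$ the map $F_0$ is bounded together with its first two derivatives. There \eqref{e:first1} and \eqref{e:first2} hold with a constant depending on $\eta$.

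Assume then that $\rho(x)=\delta(x)<\frac\eta2$, and let $\bar x$ be a point of $S$ nearest to $x$. Write $\mathcal R(h+\xi)=h+d\mathcal R_h(\xi)+Q(\xi)$, where $Q$ vanishes to second order at $0$. Since $\mathcal R(T_j)=T_j$ and $\sum_j\psi_j=1$, the affine terms cancel in
\begin{equation}\label{e:quad}
F_0-\bar H=Q(\bar H-h)-\sum_j\psi_jQ(T_j-h)=O(\rho^{2\alpha})\,.
\end{equation}
Next, as a function of $y$,
\[
h^{-1}T_j(y)=h^{-1}H(x_j)+\omega_{\bar x}(y-x_j)+O(\rho^{1+\alpha})\,.
\]
The points $\bar x$ and $x_j$ lie in $S$, where $H$ is $\omega$-horizontal. It follows that $\pi(h^{-1}T_j(y))=\omega_{\bar x}(y-\bar x)+O(\rho^{2\alpha})$. Multiply by $\psi_j$, sum over $j$ and use \eqref{e:quad}. For $f:=h^{-1}F_0-\Id$ this gives
\[
f=O(\rho^\alpha)\,,\qquad\pi(f(y))=\omega_{\bar x}(y-\bar x)+O(\rho^{2\alpha})\,,
\]
which contains \eqref{e:first2}. Finally $\Theta_i=(\Id+f)^{-1}\partial_if$, and therefore
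\[
D_i=\big(\partial_i\pi(f)-\omega_i(\bar x)\big)+\big(\omega_i(\bar x)-\omega_i\big)-\pi\big((\Id+f)^{-1}f\,\partial_if\big)\,.
\]
At the point $x$ each of the three terms is bounded by $C\rho^{2\alpha-1}$ and its gradient by $C\rho^{2\alpha-2}$, while $|\Theta_i|+\rho|\nabla\Theta_i|\leq C\rho^{\alpha-1}$. This is \eqref{e:first1}.\qed

\appendix
\section{Lipschitz embeddings}

For Lipschitz maps the classical count of parameters in the Gauss equation is still an obstruction.

\begin{proposition}\label{p:lip}
If $4k<(n-1)(r-1)$, the trivial bundle $E$ of rank $r$ over any closed $n$-manifold has a metric connection $\nabla$ for which $\mathscr P^1_k(E,\nabla)$ is empty.
\end{proposition}

\begin{proof}
If $U\in\mathscr P^1_k(E,\nabla)$, then \eqref{e:parallel2} gives $U^\T dU=\omega$ almost everywhere. By mollification, $d\omega=dU^\T\wedge dU$ in distributions, and hence almost everywhere. Splitting $dU$ into its components in the range of $U$ and in the orthogonal complement, we see that at almost every point the curvature $d\omega+\omega\wedge\omega$ has the form $A^\T\wedge A$, for some $A\in(\R^n)^*\otimes\R^{k\times r}$. These tensors form a semialgebraic subset of $\Lambda^2(\R^n)^*\otimes\so(r)$ of dimension at most $nkr<\binom n2\binom r2$, so its closure is a proper subset. It suffices to choose a connection whose curvature at one point lies outside this closure.
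\end{proof}

\end{document}
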